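\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ol}{\overline}
\newcommand{\red}{\mathrm{red}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem*{condition}{Condition (T)}

\begin{document}
\title[Moduli of Non-Uniruled Manifolds]
{Quasi-Projectivity of Reduced Moduli Spaces\\ of Non-Uniruled Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using $L^2$-estimates on affine varieties, the reduced moduli space of
non-uniruled polarized manifolds is shown to be quasi-projective. For nef
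canonical bundles the non-reduced structure is included. The more general
assertion of Schumacher and Tsuji, which admits uniruled manifolds, was
refuted by Koll\'ar; a short counterexample with rational surfaces is given.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Moduli spaces of polarized manifolds arise as quotients of Hilbert schemes.
General theory provides these quotients as algebraic spaces
(\cite{kemo,ko1}), and it is a separate problem to embed them into projective
space. E.~Viehweg (\cite{v}) solved it for manifolds with semi-ample canonical
bundle, by means of the weak positivity of direct images and an extension
theorem of O.~Gabber. G.~Schumacher and H.~Tsuji (\cite{st}) announced as
their main result the solution for all non-uniruled manifolds. Their Theorem~1
says more: every moduli space of polarized manifolds that is a proper quotient
of an open part of a Hilbert scheme should be quasi-projective.

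\emph{In that generality the theorem is false.} J.~Koll\'ar (\cite{ko2}) found
counterexamples among rational varieties, and the paper was retracted
(\cite{st2}). Koll\'ar pointed out that the case of non-uniruled manifolds
whose canonical bundle is not nef remained open, and we know of no later proof
of it. One difficulty is that moduli spaces need not be normal or compact. The
criterion of C.~Li, X.~Wang and C.~Xu (\cite{lwx}) assumes normality, and the
recent theorem of X.~Jiang (\cite{ji}) on good minimal models concerns the
normalization, unless the non-normal locus is compact.

Let $G=SL(N+1,\C)$, and let $\cH$ be a $G$-invariant open subscheme of the
Hilbert scheme of $\PP_N$ for a fixed Hilbert polynomial, with universal
family $f:\cX\to\cH$. We assume that the fibers $X_x$ are connected manifolds
of dimension $n\geq1$ and degree $d$, embedded by the complete linear system
of $L=\cO(1)$. The orbits are the isomorphism classes of the pairs $(X_x,L)$.
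If the action is proper, the moduli space $\cM=\cH/G$ is a separated algebraic
space. For non-uniruled fibers properness holds by \cite{mm}.

\begin{theorem}\label{main}
Assume that the manifolds $X_x$ are not uniruled.
\begin{enumerate}
\item[(i)] The reduced moduli space $\cM_\red$ is quasi-projective.
\item[(ii)] The space $\cM$ itself is quasi-projective if, for some
$m>(n+1)d$, the sheaf
$$
\cE=f_*\cO_\cX\big(mK_{\cX/\cH}+(n+1)L\big)
$$
is locally free and commutes with base change. This is so if all $K_{X_x}$ are
nef.
\item[(iii)] Statement {\rm(i)} also holds if polarizations are taken up to
numerical equivalence.
\end{enumerate}
\end{theorem}

Thus Koll\'ar's question has a positive answer for reduced spaces. Without the
hypothesis of (ii) we do not prove the non-reduced statement of \cite{st}, and
numerical polarizations are treated only in the reduced case. Non-uniruledness
is needed already in dimension two:

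\begin{theorem}\label{counter}
There is a space $\cH$ of rational surfaces on which $G$ acts properly and for
which $\cM_\red$ is not quasi-projective.
\end{theorem}

As in \cite{st}, we first construct a metric and then produce sections. The
metric lives on $\det\cE$ and comes from the integrals $\int|s|^{2/m}$ of
M.~S.~Narasimhan and R.~R.~Simha (\cite{ns}). It is semi-positive, it satisfies
polynomial bounds, and invariant sections decay along every orbit. The choice
of $\cE$, and the idea of using its positivity to find invariant sections on
the Hilbert scheme, are Viehweg's.

In the second step bounded sections are extended from orbits to $\cH$. This is
done on affine open sets, where an induction and H\"ormander's estimate deal
with arbitrary singularities. No degenerate fibers are considered. Hence we
need no Hodge theory, semi-stable reduction or Gabber extension, and no Lelong
numbers, which is where \cite{st} fails. Apart from classical tools we quote
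three theorems, each about one manifold or a smooth family over a disc. They
are stated as (A), (B) and (C) below. For nef canonical bundles only (C) is
needed.

\section{Tame hermitian metrics}

Schemes are of finite type over $\C$, and points are closed points. A metric
on a line bundle is a continuous hermitian metric on its restriction to the
reduced space. On $\C^\nu$ we put $\rho(z)=2+|z|^2$. Since $\rho\geq2$,
constants can be absorbed into powers of $\rho$. A continuous function on an
algebraic set $V\subset\C^\nu$ is called plurisubharmonic if its pull-back to
every holomorphic disc in $V$ is subharmonic.

\begin{definition}
A continuous function $\psi:V\to\mathbb R$ is \emph{tame} if there is $c>0$
such that $|\psi|\leq c\log\rho$ and
$$
|\psi(z)-\psi(z')|\leq c\qquad\text{for all }z,z'\in V\text{ with }
|z-z'|\leq\rho(z)^{-c}.
$$
A metric on a line bundle $\lambda$ is \emph{tame and positive} over an affine
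open set $U$ if $\lambda|U$ has a generator $e$ such that $-\log\|e\|$ is tame
and plurisubharmonic for some closed embedding $U_\red\subset\C^\nu$.
\end{definition}

The tame plurisubharmonic functions include $\log\rho$. They are stable under
sums, positive multiples and restriction to algebraic subsets.

We use two facts from real algebraic geometry (\cite[\S\S2.2, 2.6]{bcr}). A set
defined from semialgebraic data by a first order formula is semialgebraic. A
semialgebraic function of one variable grows at most polynomially.

\begin{lemma}\label{semi}
Let $V\subset\C^\nu$ be an algebraic set.
\begin{enumerate}
\item[(i)] If a semialgebraic function $\eta:V\to(0,\infty)$ is bounded away
from zero on compact sets, then $\eta\geq\rho^{-c}$ for some $c$.
\item[(ii)] For a polynomial $\Delta$ and $c\in\mathbb N$ there is $c'$ such
that every $z\in V$ with $|\Delta(z)|\leq\rho(z)^{-c'}$ lies within distance
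$\rho(z)^{-c}$ of a zero of $\Delta|V$.
\end{enumerate}
\end{lemma}

\begin{proof}
The supremum of $1/\eta$ on $V\cap\{\rho\leq t\}$ is a finite semialgebraic
function of $t$, which gives (i). For (ii), apply (i) to the function that
equals $1$ if there is such a zero, and $|\Delta(z)|$ otherwise.
\end{proof}

\section{Direct images on the Hilbert scheme}

From now until Section~\ref{rational} the fibers are non-uniruled. We put
$b=n+1$ and fix $m>bd$. We quote the following results.

\begin{enumerate}
\item[(A)] (S.~Boucksom, J.-P.~Demailly, M.~P\u aun, Th.~Peternell
\cite{bdpp}.) The canonical bundle of a non-uniruled projective manifold has a
singular hermitian metric with semi-positive curvature current.
\item[(B)] (Y.-T.~Siu \cite{siu}, M.~P\u aun \cite{pa}.) Let $\cY\to D$ be a
smooth projective family over the unit disc, and let $F$ be a line bundle on
$\cY$ with a smooth semi-positive metric. Then every section of $mK_{Y_0}+F$
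on the central fiber extends to a section of $mK_{\cY/D}+F$.
\end{enumerate}

\begin{proposition}\label{free}
The spaces $H^0(X_x,mK_{X_x}+bL)$ are non-zero. The direct image of
$mK_{\cX/\cH}+bL$ is locally free and commutes with base change if $\cH$ is
replaced by $\cH_\red$. If all $K_{X_x}$ are nef, this holds over $\cH$.
\end{proposition}

\begin{proof}
Let $X=X_x$, and let $h$ be a metric as in (A). By Nadel's vanishing theorem
(\cite{na}) the sheaf $\cO(mK_X+jL)\otimes\mathcal I(h^{m-1})$ has no higher
cohomology for $j\geq1$. For $j=n+1$ it is therefore $0$-regular, hence
globally generated, and it is not zero.

By (B) and semicontinuity, $h^0(X_x,mK_{X_x}+bL)$ is constant along every
irreducible curve in $\cH$. So it is locally constant, and Grauert's theorem
applies over $\cH_\red$. In the nef case Kodaira vanishing gives both the
regularity of $mK_X+bL$ and base change over $\cH$.
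\end{proof}

\section{Hermitian metrics for families of non-uniruled manifolds}

In this section $\cH$ is either the given scheme or its reduction, and $\cE$
is assumed to be locally free and compatible with base change. Its rank $r$ is
locally constant and positive. The group $G$ acts on $\cE$ and on
$\lambda=\det\cE$. We write $\|g\|\geq1$ for the operator norm of $g\in G$.

We give $L$ the Fubini--Study metric. Every
$s\in\cE_x=H^0(X_x,mK_{X_x}+bL)$ then defines a continuous density $|s|^{2/m}$
on $X_x$. We set
$$
I(s)=\int_{X_x}|s|^{2/m},\qquad
\|e\|=\inf\Big\{\prod_{i=1}^r I(s_i)^{m/2}\ ;\
s_1\wedge\dots\wedge s_r=e\Big\}
$$
for $e\in\lambda_x$. Let $e_1,\dots,e_r$ be a frame of $\cE$ over an affine
open set $U$, and write $I(x,\xi)=I(\sum\xi^je_j(x))$ for $\xi\in\C^r$. This
function is continuous, and positive for $\xi\neq0$. If $S$ denotes the unit
sphere of $\C^r$, the weight $\psi=-\log\|e_1\wedge\dots\wedge e_r\|$ is
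\begin{equation}\label{weight}
\psi(x)=\max_{\xi_1,\dots,\xi_r\in S}
\Big(\log|\det(\xi_1,\dots,\xi_r)|-\frac m2\sum_i\log I(x,\xi_i)\Big).
\end{equation}
So we have defined a continuous metric. The expression in parentheses does not
change when the $\xi_i$ are rescaled.

For positivity we need the Ohsawa--Takegoshi theorem with optimal constant,
due to Z.~B\l ocki (\cite{bl}) and to Q.~Guan and X.~Zhou (\cite{gz}); see
\cite[Theorem~14.4]{hps} for this form.

\begin{enumerate}
\item[(C)] Let $\cY\to D$ be a smooth projective family with connected fibers.
Let $(F,h)$ be a singular hermitian line bundle on $\cY$ with semi-positive
curvature and $h|Y_0\not\equiv\infty$. Every square integrable holomorphic
section $s$ of $K_{Y_0}+F$ extends to a holomorphic section $\sigma$ of
$K_{\cY/D}+F$ such that the mean value of $\int_{Y_t}|\sigma|^2_h$ over $D$ is
at most $\int_{Y_0}|s|_h^2$.
\end{enumerate}

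The next argument is known. It combines the $L^{2/m}$-extension of
B.~Berndtsson and M.~P\u aun (\cite{bp}) with the mean value argument of
\cite{gz,hps}.

\begin{lemma}\label{psh}
The function $\psi$ is plurisubharmonic.
\end{lemma}

\begin{proof}
Pull the family back to a neighborhood of $\ol D$ by a holomorphic map to $U$.
We must show that the mean of $\psi$ over $D$ is at least $\psi(0)$.

Let $I(0,\xi)=1$. Let $\mu<\infty$ be the infimum of the mean values
$J(\sigma)$ of $I(t,\sigma(t))$, taken over all holomorphic $\sigma:D\to\C^r$
with $\sigma(0)=\xi$. Such a $\sigma$ is a section of $mK_{\cY/D}+bL$. If
$e^{-\varphi}$ is the metric of $L$, then $|\sigma|^{-2(m-1)/m}e^{-b\varphi/m}$
is a semi-positive singular metric $h$ on $F=(m-1)K_{\cY/D}+bL$, and
$\int_{Y_0}|\sigma|_h^2=1$. Let $\sigma'$ be the extension of $\sigma|Y_0$
given by (C). H\"older's inequality, applied to
$$
|\sigma'|^{2/m}=\big(|\sigma'|_h^2\big)^{1/m}\big(|\sigma|^{2/m}\big)^{1-1/m},
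$$
yields $J(\sigma')\leq J(\sigma)^{1-1/m}$. Hence $\mu\leq\mu^{1-1/m}$, that is,
$\mu\leq1$.

Now choose $\xi_i$ with $I(0,\xi_i)=1$ and
$\psi(0)=\log|\det(\xi_1,\dots,\xi_r)|$, and extensions $\sigma_i$ with
$J(\sigma_i)\leq e^\varepsilon$. By (\ref{weight}), almost everywhere
$$
\psi(t)\geq\log|\det(\sigma_1(t),\dots,\sigma_r(t))|
-\frac m2\sum_i\log I(t,\sigma_i(t)).
$$
The first term on the right is subharmonic. By Jensen's inequality the mean of
$\psi$ is thus at least $\psi(0)-mr\varepsilon/2$, for every $\varepsilon>0$.
\end{proof}

\begin{lemma}\label{tame}
The function $\psi$ is tame for any closed embedding $U_\red\subset\C^\nu$.
\end{lemma}

\begin{proof}
By (\ref{weight}) it suffices to find $c$ such that for all $\xi\in S$
\begin{gather}
\rho(x)^{-c}\leq I(x,\xi)\leq\rho(x)^c,\label{size}\\
|I(y,\xi)-I(x,\xi)|\leq\tfrac12I(x,\xi)\qquad\text{if }|y-x|\leq\rho(x)^{-c}.
\label{osc}
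\end{gather}
We view $\PP_N$ as a real algebraic submanifold of the euclidean space of
hermitian matrices; this induces the Fubini--Study metric. The volume forms
$dV_x$ of the fibers have constant total mass $v$. We have
$I(x,\xi)=\int_{X_x}\theta(x,\xi,z)\,dV_x(z)$, where $\theta$ is, up to a
constant, the $(2/m)$-th power of the pointwise norm of $\sum\xi^je_j(x)$. The
function $\theta$ is continuous and semialgebraic. Lemma~\ref{semi}(i), applied
to $1/\max_{\xi,z}\theta$, gives the upper bound in (\ref{size}).

Let $\eta(x)$ be the supremum of all $\eta\leq1$ with the following property:
for every $\xi\in S$ there is a ball $B$ of radius $\eta$, centered on $X_x$,
with $\theta(x,\xi,\cdot)\geq\eta$ on $B\cap X_x$. This function is
semialgebraic. Over a compact subset of $U$, the function $\theta$ is uniformly
continuous and $\max_z\theta\geq I/v$ is bounded away from zero, so $\eta$ is
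bounded away from zero there. Hence $\eta\geq\rho^{-c}$. By Lelong's inequality
the volume of $B\cap X_x$ is at least a fixed multiple of $\eta^{2n}$. This
proves (\ref{size}), say with the integer $c$.

Call $y$ \emph{close} to $x$ if the nearest point map $p:X_y\to X_x$ is a
well-defined $C^1$-diffeomorphism and
$$
\big|\theta(y,\xi,z)-\theta(x,\xi,p(z))\,|\mathrm{Jac}\,p(z)|\big|
\leq\rho(x)^{-c}/2v
\qquad(\xi\in S,\ z\in X_y).
$$
This condition is semialgebraic in $(x,y)$, and by integration it implies the
inequality in (\ref{osc}). It holds on a neighborhood of the diagonal, because
the fibers of a smooth proper family vary continuously in the
$C^\infty$-topology. Let $\delta(x)$ be the supremum of all $\delta\leq1$ such
that every $y\in U$ with $|y-x|\leq\delta$ is close to $x$.
Lemma~\ref{semi}(i) applies to $\delta$ and gives (\ref{osc}) with a larger
$c$.
\end{proof}

\begin{lemma}\label{decay}
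For every $x\in\cH$ there is a constant $C$ such that
$\|g\cdot e\|\leq C\|g\|^{-br}\|e\|$ for all $e\in\lambda_x$ and $g\in G$.
\end{lemma}

\begin{proof}
Let $X=X_x$. We first claim that $\int_X\|\ell\|^{-2b/m}dV$ is bounded as
$\ell$ runs through the linear forms of norm one, where
$\|\ell\|=|\ell(z)|/|z|$. By compactness we may work near one form $\ell_0$ and
one point of $X$. At this point $\ell_0|X$ vanishes to some order $k\leq d$,
and we may assume $k\geq1$. In suitable coordinates $(\zeta_1,\zeta')$ the
Weierstrass preparation theorem with parameters gives
$$
\|\ell\|^{-2b/m}\leq C\prod_{j=1}^k|\zeta_1-\alpha_j|^{-2b/m}
\leq C\sum_{j=1}^k|\zeta_1-\alpha_j|^{-2bk/m},
$$
where the roots $\alpha_j$ depend on $(\ell,\zeta')$. Since $bk<m$, the integral
with respect to $\zeta_1$ is uniformly bounded. This proves the claim.

For each $g$ there is a form $\ell$ of norm one with
$|gz|\geq\|g\|\,|\ell(z)|$ for all $z$. Therefore
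$$
I(g\cdot s)=\int_X\Big(\frac{|z|}{|gz|}\Big)^{2b/m}|s|^{2/m}
\leq C(s)\,\|g\|^{-2b/m}.
$$
We apply this to a basis of $\cE_x$.
\end{proof}

Since $r\geq1$, the three lemmas give the result of the first step.

\begin{theorem}\label{metric}
The metric on $\lambda=\det\cE$ is tame and positive over every affine open set
on which $\cE$ is trivial. For every $x\in\cH$ and $e\in\lambda_x$ the function
$\|g\|\cdot\|g\cdot e\|$ is bounded on $G$.
\end{theorem}

\section{$L^2$-methods on affine varieties}

We use H\"ormander's estimate in the following form
(\cite[Theorem~4.4.2]{ho}; for manifolds \cite{de}). Let $w:Y^\circ\to\C^q$ be a
locally biholomorphic map from a Stein manifold, which we equip with the
induced flat metric, and let $\varphi$ be plurisubharmonic on $Y^\circ$. If $v$
is a smooth $\ol\partial$-closed $(0,1)$-form with
$\int|v|^2e^{-\varphi}<\infty$, then $v=\ol\partial u$ for a smooth function $u$
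with $\int|u|^2e^{-\varphi}(1+|w|^2)^{-2}<\infty$.

Conditions like tameness, and the cut-off construction below, are classical in
the theory of entire functions with growth conditions (cf.\ \cite{ho2}).
Related extension theorems with a small loss are known for ample bundles on
projective varieties (\cite{bost}) and for plurisubharmonic functions
(\cite{cgz}).

\begin{proposition}\label{affine}
Let $Z\subset V\subset\C^\nu$ be algebraic sets, let $\psi$ be tame and
plurisubharmonic on $V$, and let $P$ be a polynomial with $|P|=O(e^\psi)$ on
$Z$. For every $\varepsilon>0$ there are an integer $k\geq1$ and a polynomial
$Q$ such that
$$
Q=P^k\ \text{ on }Z,\qquad |Q|=O(e^{k\psi}\rho^{k\varepsilon})\ \text{ on }V.
$$
\end{proposition}

\begin{proof}
We use Noether induction on $V$, and may assume $Z\neq V$. Let $Y\not\subset Z$
be an irreducible component of $V$, of dimension $q$, and let $V'$ be the union
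of $Z$ and the other components. If $q=0$, a solution on $V'$ is also one on
$V$. So let $q\geq1$.

A general linear map $w:Y\to\C^q$ is finite, and $R=2+|w|^2$ is comparable to
$\rho$ on $Y$. Let $y\in\cO(Y)$ generate the function field of $Y$ over
$\C(w)$. Every non-zero ideal of $\cO(Y)$ contains a non-zero element of
$\C[w]$. So there is a non-zero $\Delta\in\C[w]$ that is divisible by the
discriminant of $y$ and agrees on $Y$ with a polynomial vanishing on $V'$. The
affine manifold $Y^\circ=Y\cap\{\Delta\neq0\}$ is a finite unramified covering
of $\C^q\setminus\{\Delta=0\}$.

The set $Z'=V'\cup(Y\setminus Y^\circ)$ is a proper algebraic subset of $V$. By
induction there is a solution $(k_1,Q_1)$ on $Z'$ for $\varepsilon/2$. We
replace $(Z,P,\psi,\varepsilon)$ by
$(Z',Q_1,k_1(\psi+\frac\varepsilon2\log\rho),\varepsilon/2)$, and so may assume
that $Z=Z'$. It now suffices to find for every $k$ a polynomial $Q$ with
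$Q=P^k$ on $Z$ and
\begin{equation}\label{goal}
|Q|\leq Ce^{k\psi}R^c\qquad\text{on }Y^\circ.
\end{equation}
Here and below, constants $C$ may depend on $k$, whereas \emph{exponents $c$ do
not}. Both may change from line to line.

\smallskip\noindent\emph{Construction of $Q$.}
Put $t=|\Delta|R^\beta$. If $\beta$ is large, then
\begin{equation}\label{tube}
|P|\leq Ce^\psi\qquad\text{on }Y\cap\{t\leq1\}.
\end{equation}
Indeed, by Lemma~\ref{semi}(ii) a point $z$ of this set lies within
$\rho(z)^{-c}$ of some $z'\in Z$, with $c$ as large as we wish. By tameness,
$\psi(z')-\psi(z)$ is then bounded and $|P(z)-P(z')|\leq e^{\psi(z)}$.

Let $\chi$ be a smooth function of $t$ that equals $1$ for $t\leq1/2$ and $0$
for $t\geq1$. The form $v=P^k\Delta^{-q-1}\ol\partial\chi$ on $Y^\circ$ is
$\ol\partial$-closed and supported in $\{1/2\leq t\leq1\}$. By (\ref{tube}) it
satisfies $|v|\leq Ce^{k\psi}R^c$. We solve $\ol\partial u=v$ with the weight
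$2k\psi+c\log R$, for a large $c$, and put
$$
Q=\chi P^k-\Delta^{q+1}u.
$$
This function is holomorphic on $Y^\circ$, and
\begin{equation}\label{L2}
\int_{Y^\circ}(|u|^2+|Q|^2)\,e^{-2k\psi}R^{-c}<\infty.
\end{equation}

\smallskip\noindent\emph{Algebraicity.}
The holomorphic function
$$
h=(Q-P^k)\Delta^{-q-1}=(\chi-1)P^k\Delta^{-q-1}-u
$$
is square integrable against a negative power of $R$. The same holds for the
traces $\mathrm{Tr}(hy^j)$ on $\C^q\setminus\{\Delta=0\}$. So these traces
extend to entire functions, which are polynomials by the mean value
inequality. Write $h=\sum_{i<\deg w}h_iy^i$ with $h_i$ holomorphic on
$\C^q\setminus\{\Delta=0\}$. The linear system
$\mathrm{Tr}(hy^j)=\sum_ih_i\mathrm{Tr}(y^{i+j})$ has the discriminant of $y$ as
its determinant. By Cramer's rule $\Delta h\in\cO(Y)$. Hence
$Q-P^k\in\Delta\cO(Y)$, and by the choice of $\Delta$ it is the restriction of a
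polynomial vanishing on $Z$.

\smallskip\noindent\emph{The pointwise estimate.}
For $z\in Y^\circ$ consider the ball around $w(z)$ of radius
$$
\delta=\min(1,|\Delta(z)|)\,R(z)^{-\gamma}.
$$
If $\gamma$ is large, independently of $z$ and $k$, then $R$ and $t$ differ on
this ball from their central values by a factor of at most $2$. In particular
the ball lifts to a sheet $B\subset Y^\circ$ through $z$, and the lifting map is
bounded by a fixed multiple of $R(z)$. We increase $\gamma$ once more. By
Cauchy's estimate and tameness, $|\psi-\psi(z)|$ is then uniformly bounded on
$B$.

If $t(z)\geq1/4$, then $\delta\geq R(z)^{-c}$, and (\ref{goal}) follows from
(\ref{L2}) and the mean value inequality for $Q$ on $B$. If $t(z)<1/4$, then
$\chi=1$ on $B$, so that $u$ is holomorphic there. Now the mean value inequality
gives $|u|\leq C|\Delta|^{-q}e^{k\psi}R^c$ at $z$. Together with (\ref{tube})
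this yields (\ref{goal}) for $Q=P^k-\Delta^{q+1}u$.
\end{proof}

\section{A criterion for quasi-projective quotients}

Let $\ol\cH$ be any projective $G$-scheme with a linearized ample line bundle
$A$. Let $\cH\subset\ol\cH$ be an invariant open subscheme on which $G$ acts
properly, and let $\lambda$ be a linearized line bundle on $\cH$ with a metric.
The schemes may be reducible and non-reduced.

\begin{condition}\leavevmode
\begin{enumerate}
\item[(i)] There is a covering of $\cH$ by Zariski open sets, permuted by $G$,
such that the metric is tame and positive over every affine open subset of any
of them.
\item[(ii)] For every $x\in\cH$ and $e\in\lambda_x$ the function
$\|g\|\cdot\|g\cdot e\|$ is bounded on $G$.
\end{enumerate}
\end{condition}

\begin{theorem}\label{criterion}
Under condition {\rm(T)} there is a $G$-invariant morphism $\Phi$ from $\cH$ to
a projective space whose non-empty fibers are, as sets, the orbits. The
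quotient $\cH/G$ is quasi-projective.
\end{theorem}

The second assertion follows from the first. Indeed, $\cH/G$ is a separated
algebraic space of finite type, its points are the orbits, and invariant
morphisms factor through it (\cite{kemo,ko1}). So it is quasi-finite over a
projective space. By Zariski's main theorem (\cite[II.6]{kn}) it is an open
subscheme of a scheme that is finite over this projective space.

\section{Extension of sections over non-reduced spaces}

We keep the notation of the criterion. A section $a\in H^0(\ol\cH,A)$ is called
\emph{admissible} if the affine set $\{a\neq0\}$ lies in a member of the
covering in (T)(i).

\begin{proposition}\label{extend}
Let $Z\subset\cH$ be a reduced closed subscheme, and let
$\tau\in H^0(Z,\lambda^p)$, $p\geq1$, have bounded norm. If $a$ is admissible,
then some power $(\tau a)^k$ extends to a section of $(\lambda^p\otimes A)^k$
on $\cH$.
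\end{proposition}

\begin{proof}
Let $U=\{a\neq0\}$. Choose a generator $e$ of $\lambda^p|U$ and an embedding of
$V=U_\red$ such that $\psi=-\log\|e\|$ is tame and plurisubharmonic. On
$Z\cap U$ we have $\tau=Pe$ with $|P|=O(e^\psi)$. Fix a metric on $A$ over
$\ol\cH$. The coordinates of $V$ are quotients of global sections by powers of
$a$, so $\rho\leq C\|a\|^{-c}$ for some $c>0$. We apply
Proposition~\ref{affine} with $\varepsilon=1/(2c)$. Squaring, we may assume
$k\geq2$, and we lift $Q$ to a function on the affine scheme $U$. Then the
section
$$
\sigma=Q\,e^ka^{k-1}
$$
has bounded norm on $U$, and $a\sigma=(\tau a)^k$ on $Z\cap U$.

Cover $\cH$ by finitely many open sets $\mathrm{Spec}\,B$ on which $\lambda$
and $A$ are trivial. The element $\sigma\in B_a$ is locally bounded near every
point of $\mathrm{Spec}\,B$. So it is regular on the normalization of each
irreducible component that meets $U$. It is therefore integral over $B$ modulo
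each minimal prime of $B_a$, and hence integral over $B$. Thus the powers of
$\sigma$ span a finite $B$-module.

Consequently there is $j$, the same for all charts, such that $a^j\sigma^l$
lifts to $B$ for all $l$, and $a^j$ annihilates the kernel of $B\to B_a$. After
multiplication by $a^j$ the local lifts agree on overlaps, so that
$a^{2j}\sigma^l$ extends to $\cH$. For $l=2j+1$ we obtain an extension of
$(a\sigma)^l$ that vanishes wherever $a$ does. Its restriction to $Z$ is
$(\tau a)^{kl}$.
\end{proof}

\section{Proof of the criterion}

Since the action is proper, the orbits are closed in $\cH$ and the stabilizers
are finite, of bounded order. Replacing $\lambda$ and $A$ by powers, we may
assume that each stabilizer $G_x$ acts trivially on $\lambda_x$ and $A_x$, and
that the admissible sections have no common zero on $\cH$. These sections span
a finite-dimensional $G$-module $W$, with a basis $a_1,\dots,a_q$ of admissible
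sections. Choose $p\geq1$ such that the matrix coefficients of $W$ are
$O(\|g\|^p)$, and put
$$
\Lambda=\lambda^p\otimes A.
$$

\begin{lemma}\label{separate}
For every $x\in\cH$ some positive power of $\Lambda$ has an invariant section
$s$ with $s(x)\neq0$. If $y\notin Gx$ is given, one can achieve $s(y)=0$.
\end{lemma}

\begin{proof}
On $Gx\simeq G/G_x$ choose nowhere vanishing invariant sections $\tau$ of
$\lambda$ and $\alpha$ of $A$. Choose $a\in W$ with $a(x)=\alpha(x)$. After
averaging, $a$ is fixed by $G_x$. The equation
$g\cdot a=\sum_i\phi_i(gx)\,a_i$ then defines regular functions $\phi_i$ on
$Gx$ with $\phi_i(gx)=O(\|g\|^p)$. Evaluating it at $gx$ we get
\begin{equation}\label{unity}
\sum_i\phi_ia_i=\alpha\qquad\text{on }Gx.
\end{equation}
By (T)(ii) the sections $\phi_i\tau^p$ are bounded. We extend them by zero to
$Gy$, if $y$ is given. Proposition~\ref{extend} provides a common exponent $k$
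and sections $\sigma_i\in H^0(\cH,\Lambda^k)$ that equal $(\phi_i\tau^pa_i)^k$
on $Gx$ and vanish on $Gy$.

The translates of the $\sigma_i$ span a finite-dimensional $G$-module $W'$ of
sections vanishing at $y$. Let $\xi\in W'^*$ be evaluation at $x$ with respect
to the vector $(\tau^p\alpha)^k(x)$. Then
$$
(g\cdot\xi)(\sigma_i)=(\phi_ia_i/\alpha)^k(gx).
$$
By (\ref{unity}), one of these numbers has modulus at least $q^{-k}$. So $0$ is
not in the closure of $G\xi$. Invariant polynomials separate disjoint closed
invariant sets (\cite[Ch.~1, \S2]{git}). Hence some homogeneous invariant of
positive degree in $\mathrm{Sym}\,W'$ does not vanish at $\xi$. Its image under
multiplication of sections is the required $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
By Lemma~\ref{separate} and quasi-compactness, the invariant sections of
$\Lambda^{j!}$ have no common zero for large $j$. The pairs of points that they
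do not separate then form a decreasing sequence of closed subsets of
$\cH\times\cH$. The sequence becomes stationary, and by the lemma its
intersection is the orbit relation. Again by the Noether property, finitely
many invariant sections of one power of $\Lambda$ have no common zero and
separate all orbits. They define $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}{\rm(i)} and {\rm(ii)}]
Let $\ol\cH$ be the Hilbert scheme with a Pl\"ucker bundle $A$. In case (i) we
pass to the reductions; as taking $G$-invariants is exact,
$\cM_\red=\cH_\red/G$. By Proposition~\ref{free} and Theorem~\ref{metric},
condition (T) holds for $\det\cE$ and the covering by all open sets on which
$\cE$ is trivial. So Theorem~\ref{criterion} applies.
\end{proof}

\section{Numerical polarizations}

Here $\cH$ is reduced, and $x\sim y$ means that some isomorphism
$X_x\simeq X_y$ respects the numerical classes of $L$. As usual, the
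polarization is first replaced by a fixed multiple, so that every line bundle
numerically equivalent to $L$ has no higher cohomology and embeds $X_x$ as a
member of $\cH$. As in \cite{st}, the moduli space $\cH/\!\sim$ is taken to
exist as a separated algebraic space. Its points are the classes, and morphisms
on $\cH$ that are constant on classes factor through it.

\begin{proof}[Proof of Theorem~\ref{main}{\rm(iii)}]
The line bundles numerically equivalent to $L$ form a translate
$\pi:\cP\to\cH$ of $\mathrm{Pic}^\tau_{\cX/\cH}$. In characteristic zero $\pi$
is smooth and projective, and its fibers are disjoint unions of abelian
varieties (cf.\ \cite{kl}). The morphism $\Phi:\cH\to\PP_M$ of
Theorem~\ref{criterion} induces a morphism $\phi:\cP\to\PP_M$, which sends
$(x,L')$ to the image of the moduli point of $(X_x,L')$.

On a complex torus, the number of independent sections of a globally generated
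line bundle is the product of the non-zero elementary divisors of its Chern
class (\cite[\S3.3]{bila}). Hence $h^0(\cP_x,\phi^*\cO(k))$ is locally constant
for each $k\geq1$. By Grauert's theorem all $\pi_*\phi^*\cO(k)$ are locally free
and commute with base change. So the sheaf $\cF=(\pi,\phi)_*\cO_\cP$ on
$\cH\times\PP_M$ is flat over $\cH$, with fibers $\cF_x=\phi_*\cO_{\cP_x}$.

For a flat family of coherent sheaves on $\PP_M$, the Chow forms of the
top-dimensional support cycles define a morphism from the base to a finite
union of projective spaces (\cite{fo,km}). The sheaf $\cF_x$ depends only on
the class of $x$. Its support is the image of this class under $\Phi$, so
different classes have disjoint supports. The Chow forms therefore define an
injective morphism from $\cH/\!\sim$ to a projective scheme, and Zariski's main
theorem applies as before.
\end{proof}

\section{A moduli space of rational surfaces}\label{rational}

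We prove Theorem~\ref{counter}. The method is Koll\'ar's (\cite{ko2}): a bad
quotient is encoded by blowing up, and the polarization is chosen so as to
remember the blow-up. We apply it to configurations of points on a line, whose
quotients were studied by A.~Bia\l ynicki-Birula and A.~J.~Sommese (\cite{bs}).

Identify $\{1,\dots,7\}$ with the projective plane over $\mathbb F_2$. Any two
of its seven lines meet, and each point lies off four lines. Let
$U\subset(\PP_1)^7$ be the open set of all $p$ such that, for every
$t\in\PP_1$, the set $\{i\,;\,p_i=t\}$ is disjoint from some line.

\begin{lemma}\label{fano}
The group $PGL(2,\C)$ acts properly on $U$, and every invariant morphism $\Psi$
from $U$ to a projective space is constant.
\end{lemma}

\begin{proof}
Suppose that $p^j\to p$ and $\gamma_jp^j\to p'$ in $U$, while
$\gamma_j\to\infty$. A subsequence of the $\gamma_j$ converges to a constant
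$t'$, locally uniformly outside some point $t$. So for each $i$ we have $p_i=t$
or $p_i'=t'$. But each of these two conditions fails along a whole line, and
the two lines meet. This proves properness.

For each line $\ell$ choose $p^\ell\in U$ with $p^\ell_i=(1:0)$ for
$i\notin\ell$ and three general further entries. If $\Psi$ is not constant,
some hyperplane meets $\Psi(U)$ and avoids the seven points $\Psi(p^\ell)$. The
closure of its preimage is the zero set of an $SL(2,\C)$-invariant form of some
multidegree $(d_1,\dots,d_7)\neq0$, which vanishes at no $p^\ell$. By invariance
under the diagonal torus, each monomial of this form has total degree
$\frac12\sum d_i$ in the first coordinates. Non-vanishing at $p^\ell$ therefore
implies $\sum_{i\notin\ell}d_i\leq\frac12\sum d_i$. Summing over all lines gives
$4\sum d_i\leq\frac72\sum d_i$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{counter}]
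Let $U'\subset U$ consist of the tuples with distinct entries. For
$(p,p')\in U\times U'$ blow up the seven distinct points $(p_i,p_i')$ of
$\PP_1\times\PP_1$. This gives a smooth projective family over $U\times U'$.
Its Kodaira--Spencer map is surjective because $H^1(\PP_1\times\PP_1,T)=0$, so
the family is complete at every point.

The two rulings and the exceptional curves identify the second cohomology of
all fibers with a fixed lattice $\Gamma$ of signature $(1,8)$. The classes that
are ample on all fibers contain an open cone, and $O(\Gamma)$ acts properly
discontinuously on the vectors of positive square. So we can choose
$L\in\Gamma$ with trivial stabilizer in $O(\Gamma)$, very ample and without
higher cohomology on all fibers. An isomorphism of polarized fibers then
preserves each ruling and each exceptional curve. It is thus induced by an
element of $PGL(2,\C)^2$ that matches the two configurations.

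Let $\cH$ be the set of all images of fibers under embeddings by $|L|$. It is
constructible in the Hilbert scheme, and open in the classical topology by
completeness. So it is Zariski open. Suppose that $x_j\to x$ and $g_jx_j\to x'$
in $\cH$. By completeness both sequences come from convergent sequences in
$U\times U'$, and the $g_j$ are induced by elements $\gamma_j\in PGL(2,\C)^2$
that carry one to the other. By Lemma~\ref{fano} a subsequence of the $\gamma_j$
converges, and hence so does a subsequence of the $g_j$. Thus $G$ acts properly.

Finally, for fixed $p'$ the moduli map $U\to\cM_\red$ is invariant and separates
the orbits of $PGL(2,\C)$. It is not constant, so by Lemma~\ref{fano} the space
$\cM_\red$ is not quasi-projective.
\end{proof}

On these surfaces linear and numerical equivalence agree, so the example applies
to both notions of polarization. The proof of Theorem~\ref{main} breaks down for
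them at Proposition~\ref{free}: the sheaf $\cE$ is zero for large $m$.

\end{document}
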